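\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ee}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title{The free entropy of the multivariate $q$-Gaussian distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the microstates free entropy $\chi$ and the non-microstates free entropy $\chi^*$ of $d$ $q$-Gaussian variables, the limit of $d$ independent SYK models. We show that $\chi$ is always finite, and that $\chi<\chi^*$ for every $q\neq0$ once $d$ is large. In the limit $d\to\infty$, $q^2d\to\alpha$ we compute $\chi^*/d$ for all $\alpha$ and $\chi/d$ for $\alpha<27/4$. The two entropies agree to leading order if and only if $\alpha\le16/3$.
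\end{abstract}

\section{Introduction}

The $q$-Gaussian variables of Bo\.zejko and Speicher \cite{BS,BKS} interpolate between fermionic, free and classical Gaussian families. Pluma and Speicher \cite{PS} showed that $d$ independent SYK Hamiltonians on $n$ fermions, with interaction length about $\sqrt{\lambda n}$, converge to a $q$-Gaussian tuple $X=(X_1,\dots,X_d)$ with $q=\pm e^{-2\lambda}$. They pointed out that no workable analytic description of this limit is known for $d>1$, and named free entropy as one of the questions held back by this. That question is our subject.

Voiculescu defined free entropy in two ways: $\chi$ measures the volume of matrix approximations \cite{V2}, and $\chi^*$ is an integral of free Fisher information \cite{V5}. One always has $\chi\le\chi^*$ \cite{BCG}, with equality for suitable convex potentials \cite{Da16,Je20}. Counterexamples to equality in general are very recent; see \cite{Je26} and the references there. For the $q$-Gaussians, Dabrowski \cite{Da14} proved finiteness of the Fisher information for small $q$, and Miyagawa and Speicher \cite{MS} did so for all $-1<q<1$. It follows from these works that $\chi^*(X)$ is finite and that the free entropy dimension is $d$. For $q$ very small in terms of $d$, Guionnet and Shlyakhtenko \cite{GS} obtained $X$ from a semicircular family by free transport. To our knowledge, the size of either entropy and the relation between the two have remained unknown outside this perturbative range.

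We find that the answer is governed by $q^2d$. If $d\to\infty$ and $q^2d\to\alpha$, then
\begin{align*}
\chi^*(X)/d&\longrightarrow\tfrac12\log(2\pi e)-\tfrac\alpha8+\Delta(\alpha)&&\text{for all }\alpha\ge0,\\
\chi(X)/d&\longrightarrow\tfrac12\log(2\pi e)-\tfrac\alpha8&&\text{for }\alpha<27/4,
\end{align*}
where $\Delta$ is an explicit function which vanishes exactly for $\alpha\le16/3$. Our main result, Theorem \ref{thm:gap}, says that $\chi^*-\chi$ is of order $d$ for every $\alpha>16/3$, and that $-\infty<\chi<\chi^*$ for every fixed $q\ne0$ and large $d$. So the two entropies already differ for the $q$-Gaussians, although their conjugate variables are entire power series. They even differ for tuples which are joined to a semicircular family by a Lipschitz path of generators of the same $C^*$-algebra.

Several ideas come from elsewhere. The diagrams which dominate for large $d$ are ternary trees, as in Ferrari's melonic limit of matrix models \cite{Fe}. We treat $\chi^*$ as an estimation problem, whose solution turns out to be the state evolution of a spiked tensor model \cite{LMLKZ}. Our lower bound for it imitates approximate message passing, compare \cite{MW}. Our upper bound is a dual certificate in the spirit of \cite{SW,SoW}, which here has to work for polynomials of all degrees at fixed $d$. Its crudest form, Lemma \ref{lem:crude}\,i), is close to the cumulant bound on Fisher information in \cite{Je26}. For $\chi$ we combine stationary Langevin dynamics, used for entropy dimension in \cite{Sh,Da14}, with transport along a path of laws, used for convex potentials in \cite{DGS}.

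Below $16/3$ we prove equality only up to $o(d)$. We return to this in the final section.

\section{Preliminaries}

\subsection{Pair partitions and ternary trees}

Let $H=\CC^d$ with basis $e_1,\dots,e_d$. We identify tensors with linear combinations of words. We write $\|\cdot\|_0$ for the norm, and $(\cdot,\cdot)$ for the bilinear form, in which the words are orthonormal. Define the isometry
$$B:H\to H^{\otimes3},\qquad Bv=d^{-1/2}\sum_je_j\otimes v\otimes e_j,$$
and let $B_p$ be $B$ acting on the $p$-th factor of a tensor.

Let $\cT_k$ be the set of planar ternary trees with $k$ internal nodes. Its size $N_k=\frac1{2k+1}\binom{3k}k$ satisfies $N_k\le(27/4)^k$ and $N_k^{1/k}\to27/4$. For $F\in\cT_k$ we define an isometry $t_F:H\to H^{\otimes(2k+1)}$. It is the identity for $k=0$, and $t_F=(t_{F_1}\otimes t_{F_2}\otimes t_{F_3})B$ if $F$ has the subtrees $F_1,F_2,F_3$. Thus $d^{k/2}t_Fe_i$ is the sum of all words $w$ such that $iw$ is constant on the blocks of a pair partition $\pi_F$ of $\{0,\dots,2k+1\}$. This partition has $k$ crossings.

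The proofs of all lemmas are collected in Section \ref{sec:proofs}.

\begin{lemma}\label{lem:trees}
For $F\ne F'$ in $\cT_k$, the operator $t_{F'}^*t_F$ is a scalar in $[0,1/d]$. There are numbers $\lambda_d\to1$ such that $\sum_{F'\in\cT_k}t_{F'}^*t_F\le\lambda_d^{k+1}$ for all $k$ and all $F\in\cT_k$.
\end{lemma}

\subsection{The $q$-Gaussian distribution}

Let $-1<q<1$ and $d\ge2$. Throughout we put
$$c=q\sqrt d.$$
Let $P_n=\sum_{\sigma\in S_n}q^{\mathrm{inv}(\sigma)}\sigma$, let $H^n_q$ be $H^{\otimes n}$ with the inner product $\langle P_n\cdot,\cdot\rangle_0$, and let $\cF_q=\bigoplus_nH_q^n$, with vacuum $\Omega$. If $a_i^*$ is left creation of $e_i$, then $X_i=a_i+a_i^*$. The vacuum state is a trace, and the moment of a word is the sum of $q^{cr(\pi)}$ over the pair partitions $\pi$ which join equal letters \cite{BS,BKS}. We denote this functional on polynomials by $\tau_q$ or $\tau$, and its derivative in $q$ by $\dot\tau_q$. We use the known bounds \cite{BS,Bo98}
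\begin{equation}\label{eq:known}
\sum_ia_i^*a_i\le(1-|q|)^{-1},\qquad C^{-n}\le P_n\le C^n,
\end{equation}
where $C$ is locally bounded in $q$.

\begin{lemma}\label{lem:norms}
For $|q|\le1/10$, the concatenation $H_q^a\otimes H_q^b\to H_q^{a+b}$ and its inverse have norm at most $1+2|q|$. In particular, $\|\cdot\|_q$ and $\|\cdot\|_0$ differ on $H^{\otimes n}$ by a factor of at most $(1+2|q|)^n$.
\end{lemma}

Let $S=(S_1,\dots,S_d)$ be a standard semicircular family, free from $X$. The $L^2$-space of $(X,S)$ is the direct sum of the spaces $\cF_q\otimes H\otimes\cF_q\otimes\dots\otimes H\otimes\cF_q$. It is spanned by words in letters $x_i$, from the copies of $\cF_q$, and $s_i$, from the copies of $H$. We call $i$ the \emph{index} and $x$ or $s$ the \emph{colour} of a letter.

\subsection{Notation for systems of arcs}

Consider a word written on a circle, in which some letters carry distinct marks. An \emph{arc} is an open interval of the circle whose endpoints are two different unmarked letters. A \emph{system} $\sigma$ is a set of arcs without common endpoints. Letters which are not endpoints, including the marked ones, are \emph{free}. The map $\mathrm{con}_\sigma$ erases all endpoints if the two ends of each arc carry the same letter, and gives $0$ otherwise.

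Let $\iota(I,I')$ be the number of endpoints of $I'$ which lie in $I$. The numbers $\iota(I,I')$ and $\iota(I',I)$ are both $0$ if the arcs are disjoint, both $1$ if their endpoints interlace, and both $2$ if the arcs cover the circle. In the remaining case $I'\subset I$, say, they are $2$ and $0$. Put
$$w^+(\sigma)=\sum_{\{I,I'\}\subset\sigma}\min\bigl(\iota(I,I'),\iota(I',I)\bigr)+\sum_{I\in\sigma}\#\{\text{free letters in }I\},$$
and define $w^-(\sigma)$ in the same way with $\max$ in place of $\min$. Let $\cA$ be a collection of sets of marks. An arc \emph{belongs to} $\cA$ if the set of marks which it contains does. We set
$$\Phi^\pm_\cA=\sum_{\sigma\subset\cA}(\pm1)^{|\sigma|}q^{w^\pm(\sigma)}\,\mathrm{con}_\sigma .$$
For coloured words, a factor $q$ is replaced by $0$ whenever one of the two objects which produce it has colour $s$.

\begin{lemma}\label{lem:arcs}
If $\cB\subset\cA$ and $\cB$ is closed under taking subsets, then $\Phi^+_\cB=\Phi^-_{\cA\setminus\cB}\Phi^+_\cA$.
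\end{lemma}

An ordinary word is closed into a circle by a marked dummy letter $o$. The usual Wick expansion of a polynomial $Q$ then reads $Q(X)\Omega=\Phi^+_{\{\emptyset\}}Q$, and likewise for $Q(X,S)\Omega$. The inverse map $W_q=\Phi^-_{\{\emptyset\}}$ assigns to a tensor its Wick polynomial. This case of the lemma is due to Effros and Popa \cite{EP}.

We will often meet systems of $k\ge1$ arcs which all contain one given mark. Once the number of free letters is known, such a system is determined by a code. The code consists of an ordering of the $2k$ endpoints and of $2k$ integers, which count the other free letters in each arc on either side of the mark. The code with $k=1$ and both integers zero contributes $-c$ times the transpose of $B$ to $\Phi^-$. We call every other code $\delta$ a \emph{defect}, of order $k(\delta)=k$.

No two arcs of such a system are disjoint, and $\mathrm{con}_\sigma$ has norm $d^{k/2}$. So the term of $\Phi^-$ given by a defect has norm at most
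$$\ee(\delta)=|c|^k|q|^{k(k-1)/2+(\text{sum of the $2k$ integers})}.$$
The sum of these numbers over all codes of order $k$ is at most
\begin{equation}\label{eq:order-k}
(2k)!\,|c|^k|q|^{k(k-1)/2}(1-|q|)^{-2k}.
\end{equation}
Every defect has at least one factor $|q|$. Hence, for fixed $R$, bounded $c$ and $|q|\le1/10$,
\begin{equation}\label{eq:defects}
\sum_\delta\ee(\delta)R^{k(\delta)}=O(|q|).
\end{equation}

\subsection{The two free entropies}

Let $\partial_i$ be the free difference quotients and $D_i$ the cyclic derivatives. The conjugate variables $\xi_i$ of a tuple are defined by $\tau(\xi_iQ)=\tau\otimes\tau(\partial_iQ)$. Its Fisher information is $\Phi^*=\sum_i\|\xi_i\|_2^2$, and
$$\chi^*(X)=\frac d2\log(2\pi e)+\frac12\int_0^\infty\Bigl(\frac d{1+t}-\Phi^*(X+\sqrt tS)\Bigr)dt .$$

A series $\sum_wu_ww$ is \emph{entire} if $\sum_w|u_w|R^{|w|}<\infty$ for all $R$. The next lemma is essentially contained in \cite{MS}. We reprove it because we need the uniform bounds.

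\begin{lemma}\label{lem:conj}
The conjugate variables of $X$ are $\xi_i=\sum_{k\ge0}P_{2k+1}^{-1}v_{i,k}$, where $v_{i,0}=e_i$, $v_{i,1}=-cBe_i$ and $\|v_{i,k}\|_0\le k!\,|c|^k|q|^{k(k-1)/2}$. They have the form $\xi_i=D_iU_q(X)$ for a self-adjoint entire series $U_q$ which depends continuously on $q$.
\end{lemma}

For $\gamma\in[0,\infty)^d$ put
$$Y_i=\sqrt{\gamma_i}X_i+S_i,\qquad r_i(\gamma)=\|E_{W^*(Y)}X_i\|_2^2 .$$
If all $\gamma_i$ are equal to a number $\gamma$, we write $r(\gamma)$. Projecting onto $Y_i$ gives $r_i\ge\gamma_i/(1+\gamma_i)$. By \cite{V5}, the conjugate variables of $Y$ are
$$E_{W^*(Y)}S_i=Y_i-\sqrt{\gamma_i}\,E_{W^*(Y)}X_i,$$
so that $\Phi^*(Y)=\sum_i\bigl(1-\gamma_i(1-r_i)\bigr)$. For $A=\mathrm{diag}(\sqrt{a_1},\dots,\sqrt{a_d})$ with $a_i>0$, the substitution $u=1/t$ now gives
\begin{equation}\label{eq:chi-star}
\chi^*(AX)-\log\det A=\frac d2\log(2\pi e)-\frac12\sum_i\int_0^\infty a_i\Bigl(r_i(ua)-\frac{ua_i}{1+ua_i}\Bigr)du .
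\end{equation}

On $d$-tuples of Hermitian $N\times N$ matrices we use the Euclidean norm given by $N\sum_i\Tr M_i^2=N^2\|M\|_2^2$. Its standard Gaussian is the normalized GUE. The \emph{microstates} of $X$ are the tuples of operator norm at most $R$ whose moments up to order $m$ are within $\ee$ of those of $X$. Then
$$\chi(X)=\inf_{m,\ee}\limsup_{N\to\infty}N^{-2}\log\mathrm{vol}(\text{microstates}),$$
for any $R>\max_i\|X_i\|$. We use $\chi(AX)=\chi(X)+\log\det A$ from \cite{V2} and $\chi\le\chi^*$ from \cite{BCG}.

For a random tuple $M$, let $h(M)$ be $N^{-2}$ times its differential entropy. If $\chi(X)>-\infty$, uniform distributions on shrinking sets of microstates give uniformly bounded $M^N$, along a subsequence, whose moments converge to those of $X$ and for which $h(M^N)\to\chi(X)$. We call this an \emph{optimal model} of $X$.

\section{The non-microstates free entropy}

For $\alpha\ge0$ and $0\le r<1$ define
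$$\Theta(r)=\frac r{1-r}-\alpha r^3,\qquad\overline\Theta(r)=\max_{r'\le r}\Theta(r'),\qquad\Delta(\alpha)=\frac12\int_0^1\bigl(\overline\Theta-\Theta\bigr)dr .$$
We have $\Theta'(r)<0$ exactly when $3\alpha r^2(1-r)^2>1$. Hence $\Delta(\alpha)>0$ if and only if $\alpha>16/3$.

\begin{theorem}\label{thm:star}
Let $d\to\infty$ and $q^2d\to\alpha\in[0,\infty)$. Then
$$\frac{\chi^*(X)}d\longrightarrow\frac12\log(2\pi e)-\frac\alpha8+\Delta(\alpha).$$
\end{theorem}

The proof rests on two bounds for $r_i$, both in the limit of the theorem. The second is stated for two noise levels, as needed in Section \ref{sec:gap}.

\begin{lemma}\label{lem:upper}
If $\gamma>0$ and $\Theta(\bar r)>\gamma$, then $\limsup r(\gamma)\le\bar r$.
\end{lemma}

\begin{lemma}\label{lem:lower}
Let $\gamma_i=\gamma_+>0$ for $i\le d/2$ and $\gamma_i=\gamma_->0$ for $i>d/2$. Let $(\rho_+,\rho_-)$ be the smallest solution in $[0,1)^2$ of
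\begin{equation}\label{eq:fixed}
\frac{\rho_\pm}{1-\rho_\pm}=\gamma_\pm+\alpha\rho_\pm Q,\qquad Q=\frac{\rho_+^2+\rho_-^2}2 .
\end{equation}
Then $\liminf r_i(\gamma)\ge\rho_\pm$ for $i$ in the corresponding half.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:star}]
Let $\rho(\gamma)$ be the smallest solution of $\Theta(\rho)=\gamma$. By the two lemmas, $r(\gamma)\to\rho(\gamma)$ for all $\gamma>0$ except possibly the local maximum value of $\Theta$. The free Stam inequality \cite{V5} gives $1/\Phi^*(Y)\ge\gamma/\Phi^*(X)+1/d$, and therefore
$$0\le r(\gamma)-\frac\gamma{1+\gamma}\le\frac1{1+\gamma}-\frac1{\Phi^*(X)/d+\gamma}.$$
By Lemmas \ref{lem:norms} and \ref{lem:conj}, $\Phi^*(X)/d$ is bounded. So dominated convergence applies to \eqref{eq:chi-star} with $A=1$. Computing the area between the two graphs along the other axis, we get
$$\int_0^\infty\Bigl(\rho(\gamma)-\frac\gamma{1+\gamma}\Bigr)d\gamma=\int_0^1\Bigl(\frac r{1-r}-\overline\Theta(r)\Bigr)dr=\frac\alpha4-2\Delta(\alpha).$$
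This proves the theorem.
\end{proof}

\section{The microstates free entropy}

\begin{theorem}\label{thm:micro}
\begin{itemize}
\item[i)] For all $-1<q<1$ and all $d$ we have $\chi(X)>-\infty$.
\item[ii)] Let $\alpha_1<27/4$. For all sufficiently large $d$, and uniformly in $q^2d\le\alpha_1$,
$$\chi(X)-\frac d2\log(2\pi e)=\int_0^q\dot\tau_s(U_s)\,ds=-\frac{q^2d^2}8+O(\sqrt d).$$
\end{itemize}
\end{theorem}

We need three lemmas. The first compares $\chi(X)$ with the entropy of any random matrices which lie near microstates of $X$.

\begin{lemma}\label{lem:compare}
Let $M^N$ and $\tilde M^N$ be random tuples with operator norms at most $R_0$, defined along a sequence $N\to\infty$. Assume that the moments of $M^N$ converge in probability to those of $X$. Then
$$\chi(X)-\tau_q(U_q)\ge\limsup_N\Bigl(h(\tilde M^N)-\E\tr U_q(\tilde M^N)-C\,\E\|M^N-\tilde M^N\|_2^2\Bigr),$$
where $C$ depends only on $d$, $R_0$ and $q$, and is locally bounded in $q$.
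\end{lemma}

The other two connect different values of $q$. In both, $\alpha_1<27/4$ is fixed, $d$ is sufficiently large, and $q$ runs through the interval $q^2d\le\alpha_1$.

\begin{lemma}\label{lem:field}
\begin{itemize}
\item[i)] There are self-adjoint $V_i=V_i(q)\in\cF_q$ such that, for all polynomials $P$,
$$\dot\tau_q(P)=\sum_i\tau\bigl(D_iP(X)V_i\bigr).$$
The component of $V_i$ of degree $n$ is continuous in $q$ and has norm at most $C\theta^n$, where $C$ and $\theta<1$ do not depend on $q$.
\item[ii)] We have $\dot\tau_q(U_q)=-qd^2/4+O(|q|d^{3/2})$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:flow}
There is a path $q\mapsto X(q)$ of self-adjoint tuples in $C^*(S)$, Lipschitz in operator norm, such that $X(0)=S$ and each $X(q)$ is $q$-Gaussian and generates $C^*(S)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:micro}]
i) The tuple $X$ has matrix approximations \cite{Sp,PS}. After truncating their spectra we obtain bounded deterministic ones, $M^N$. Let $\tilde M^N$ be $M^N$ plus a GUE tuple conditioned to have norms at most $3$. Then $h(\tilde M^N)\to\frac d2\log(2\pi e)$, and the other terms in Lemma \ref{lem:compare} are bounded.

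ii) Let $\tilde M^N$ be an optimal model of $X(s)$. The tuple $X(t)$ is a norm limit of polynomials in $X(s)$. We apply these polynomials to $\tilde M^N$, truncate the spectra and pass to a diagonal sequence. This gives $M^N$ such that $(M^N,\tilde M^N)$ converges in moments to $(X(t),X(s))$. We may take $R_0=3$. Lemmas \ref{lem:compare} and \ref{lem:flow} yield
$$\chi(X(t))-\chi(X(s))\ge(\tau_t-\tau_s)(U_t)-C|t-s|^2 .$$
Exchanging $s$ and $t$ gives the upper bound $(\tau_t-\tau_s)(U_s)+C|t-s|^2$. Now $U_s$ is entire and continuous in $s$, and $|\dot\tau_s(w)|\le C^{|w|}$. Hence $\chi(X(s))$ has the continuous derivative $\dot\tau_s(U_s)$. We integrate from $0$ to $q$ and use Lemma \ref{lem:field}\,ii).
\end{proof}

\section{Comparison of the two entropies}\label{sec:gap}

\begin{theorem}\label{thm:gap}
\begin{itemize}
\item[i)] Let $d\to\infty$ and $q^2d\to\alpha\in[0,\infty)$. Then
$$\lim\frac{\chi^*(X)-\chi(X)}d=0\ \text{ if }\alpha\le\frac{16}3,\qquad\liminf\frac{\chi^*(X)-\chi(X)}d>0\ \text{ if }\alpha>\frac{16}3 .$$
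For $\alpha<27/4$ the limit exists and equals $\Delta(\alpha)$.
\item[ii)] For every $q_0<1$ there is $K$ such that $-\infty<\chi(X)<\chi^*(X)$ whenever $|q|\le q_0$ and $q^2d\ge K$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[i)] For every $\ee>0$ there is $q_0>0$ such that $\chi(X)<\chi^*(X)$ whenever $|q|\le q_0$ and $q^2d\ge16/3+\ee$.
\item[ii)] For large $d$ there is a Lipschitz path of generating $d$-tuples of $C^*(S)$, all with entire conjugate variables, which starts at $S$ and ends at a tuple with $-\infty<\chi<\chi^*$.
\item[iii)] If $q^2d\to\alpha>16/3$, then for large $d$ there is a diagonal matrix $A$ with $\det A=1$ and $\chi^*(AX)<\chi^*(X)$.
\end{itemize}
\end{corollary}

Part i) of the corollary follows from the two parts of the theorem by compactness. Part ii) follows from Lemma \ref{lem:flow} with $q^2d=6$. Part iii) will come out of the proof below, which depends on the following two lemmas.

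\begin{lemma}\label{lem:calculus}
Let $\alpha>16/3$. Put $a_\pm=1\pm t$, and let $\rho_\pm(u)$ be the smallest solution of \eqref{eq:fixed} for $\gamma_\pm=ua_\pm$. For all sufficiently small $t>0$,
$$\frac12\sum_\pm\int_0^\infty a_\pm\Bigl(\rho_\pm(u)-\frac{ua_\pm}{1+ua_\pm}\Bigr)du>\frac\alpha4-2\Delta(\alpha).$$
\end{lemma}

\begin{lemma}\label{lem:crude}
For $q_0<1$ there are $\kappa>0$ and $K_0\ge1$ such that the following hold for $|q|\le q_0$.
\begin{itemize}
\item[i)] If $\gamma|c|\le\kappa$, then $r(\gamma)\le4\gamma$.
\item[ii)] If $q^2j\ge K_0$ and $\gamma_1=\dots=\gamma_j=1$, then $r_i(\gamma)\ge1/2$ for every $i>j$ with $\gamma_i>0$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
i) For $\alpha<27/4$ we subtract Theorem \ref{thm:micro} from Theorem \ref{thm:star}. Now let $\alpha>16/3$ be arbitrary. Take $t$ from Lemma \ref{lem:calculus}, and let $A$ have the entries $\sqrt{a_\pm}$ on the two halves of the diagonal. The integrands in \eqref{eq:chi-star} are non-negative. By Fatou's lemma and Lemmas \ref{lem:lower} and \ref{lem:calculus},
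$$\limsup\frac{\chi^*(AX)-\log\det A}d<\frac12\log(2\pi e)-\frac\alpha8+\Delta(\alpha)=\lim\frac{\chi^*(X)}d .$$
The claim follows, because
$$\chi(X)=\chi(AX)-\log\det A\le\chi^*(AX)-\log\det A .$$
Since \eqref{eq:chi-star} does not change when $A$ is multiplied by a positive scalar, we have also proved Corollary \ref{cor}\,iii).

ii) We compare free and classical conditional expectations, as in \cite{BCG,JP}. Let $M^N$ be an optimal model of $X$ and $Z^N$ an independent GUE tuple. Put $Y_i^N=\sqrt{\gamma_i}M_i^N+Z_i^N$ and $I_N(\gamma)=h(Y^N)-h(Z^N)$. The classical identity for a Gaussian channel \cite{GSV} says
$$\frac{\partial I_N}{\partial\gamma_i}=\frac12\,\E\bigl\|M_i^N-\E[M_i^N\mid Y^N]\bigr\|_2^2 .$$
This is non-negative and bounded. Its upper limit is at most $\frac12(1-r_i(\gamma))$, since every polynomial in $Y^N$ is an admissible estimator and $M^N,Z^N$ are asymptotically free. For $T>0$ we have
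$$h(M^N)\le h(M^N+T^{-1/2}Z^N)=\frac d2\log(2\pi e)+I_N(T,\dots,T)-\frac d2\log T .$$
We integrate the derivative of $I_N$ along the diagonal from $\gamma_0$ to $T$, let $N\to\infty$ and then $T\to\infty$, and compare with \eqref{eq:chi-star}. This gives, for every $\gamma_0>0$,
\begin{equation}\label{eq:gap}
\chi^*(X)-\chi(X)\ge\frac d2\int_0^{\gamma_0}(1-r(\gamma))\,d\gamma-\limsup_NI_N(\gamma_0,\dots,\gamma_0).
\end{equation}

Take $\gamma_0=\kappa/|c|$ and $j=\lceil K_0/q^2\rceil\le2K_0d/c^2$. For large $|c|$ we have $\gamma_0\le1/8$ and $j<d$. By Lemma \ref{lem:crude}\,i), the first term in \eqref{eq:gap} is at least $3d\gamma_0/8$.

As $I_N$ is increasing, we can bound the second term along another path. We first raise $\gamma_1,\dots,\gamma_j$ from $0$ to $1$, and then the remaining coordinates from $0$ to $\gamma_0$. By Lemma \ref{lem:crude}\,ii), the result is at most $j/2+d\gamma_0/4$. Hence
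$$\chi^*(X)-\chi(X)\ge d\Bigl(\frac\kappa{8|c|}-\frac{K_0}{c^2}\Bigr),$$
which is positive for large $|c|$.
\end{proof}

\section{Proof of the lemmas}\label{sec:proofs}

\begin{proof}[Proof of Lemma \ref{lem:trees}]
By induction, the crossing graph of $\pi_F$ is a tree. The block created at the root of $F$ is the outermost one which crosses the block of $0$. After its removal, the component of the block of $0$ occupies exactly the positions of $F_2$. This determines the positions of $F_1$ and $F_3$ as well. Hence $F\mapsto\pi_F$ is injective.

We have $t_{F'}^*t_F=d^{|\pi_F\vee\pi_{F'}|-k-1}$. If $j$ blocks of $\pi_F$ are not blocks of $\pi_{F'}$, this is at most $d^{-j/2}$, and $j\ge2$ for $F\neq F'$. Given these $j$ blocks, $\pi_{F'}$ is determined by a pairing of $2j$ points with at most $k$ crossings. For $0<x<1$ the number of such pairings is at most
$$x^{-k}\sum_\pi x^{cr(\pi)}\le x^{-k}\bigl(4/(1-x)\bigr)^j,$$
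because an $x$-Gaussian has norm $2/\sqrt{1-x}$. Take $x=1-d^{-1/4}$ and sum over all sets of blocks. This gives the claim with $\lambda_d=(1+4d^{-1/4})/(1-d^{-1/4})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:norms}]
We have $P_{a+b}=(P_a\otimes P_b)R$, where $R$ is the sum of the shuffles weighted by $q^{\mathrm{inv}}$. Here
$$\|R-1\|_0\le\prod_{j\ge1}(1-|q|^j)^{-1}-1\le2|q|.$$
The self-adjoint operator $(P_a\otimes P_b)^{-1/2}P_{a+b}(P_a\otimes P_b)^{-1/2}$ is similar to $R$. So its spectrum lies in $[1-2|q|,1+2|q|]$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:arcs}]
Contracting first $\sigma_1$ and then $\sigma_2$ amounts to contracting the system $\sigma=\sigma_1\sqcup\sigma_2$. The endpoints of $\sigma_2$ are free in the first step. Let $n(I)$ be the number of arcs of $\sigma$ which strictly contain $I$. From the list of values of $\iota$ we get
$$w^+(\sigma_1)+w^-(\sigma_2)=w^+(\sigma)+2\sum_{I\in\sigma_2}n(I).$$
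The coefficient of $\mathrm{con}_\sigma$ in $\Phi^-_{\cA\setminus\cB}\Phi^+_\cA$ is therefore
$$q^{w^+(\sigma)}\prod_{I\in\sigma,\ I\notin\cB}\bigl(1-q^{2n(I)}\bigr).$$
If the product is not empty, take a maximal arc $I$ in it. An arc which contains $I$ cannot belong to $\cB$. So $n(I)=0$, and the product vanishes. In the coloured case $q^{2n(I)}$ is replaced by a product over the arcs which contain $I$, and the argument is the same.
\end{proof}

We record a consequence. Let $Q$ be a polynomial and $f$ its Wick expansion. Mark one letter of $Q$ by $p$ in all possible ways, and take $\cB=\{\emptyset\}$ and $\cA=\{\emptyset,\{p\}\}$. Then $\Phi_\cB^+$ gives the Wick expansions of both legs of the difference quotients of $Q$, with the marked letter between them recording the variable. On the other hand, $\Phi^+_\cA$ gives $f$ with one letter marked. Thus
\begin{equation}\label{eq:quotient}
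\text{Wick expansion of }\partial Q=\Phi^-_{\{\{p\}\}}\bigl(f\text{ with one letter marked in all ways}\bigr).
\end{equation}

Now let $Q=P(Y)$, so that $\partial_{X_i}Q=\sqrt{\gamma_i}\,\partial_{S_i}Q$. If the marked letter has colour $s$, the operator in \eqref{eq:quotient} is the identity. Let $\zeta$ be a homogeneous tensor whose $p$-th letter has colour $x$. By transposition we obtain, for $f=P(Y)\Omega$,
\begin{equation}\label{eq:rule}
(f,\zeta)=(f,K_p\zeta)+c\,(f,B_p\zeta)+\sum_\delta(f,E_{p,\delta}\zeta).
\end{equation}
Here $K_p$ replaces $x_i$ by $\sqrt{\gamma_i}s_i$ in position $p$, and $B_p$ inserts letters of colour $x$. The map $E_{p,\delta}$ projects some letters onto the colour $x$, inserts $k(\delta)$ copies of $d^{-1/2}\sum_jx_j\otimes x_j$ at fixed places, and multiplies by a scalar of modulus at most $\ee(\delta)$.

\begin{proof}[Proof of Lemma \ref{lem:conj}]
Consider the part of \eqref{eq:quotient} in which both legs are empty. It gives $\tau\otimes\tau(\partial_iQ)=\sum_k(f,v_{i,k})$, where $v_{i,k}$ is a sum over the $k!$ systems of $k$ arcs around a single free letter. This is the asserted formula.

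The sum of $|q|^{cr}$ over the partial pairings of $n$ points grows at most exponentially. Hence $W_q$ and its inverse extend to mutually inverse maps on entire series. With \eqref{eq:known} it follows that $\xi_i$ is an entire series in $X$, continuous in $q$. It also follows that an entire series which vanishes at $X$ is zero.

The identity $\sum_i[X_i,\xi_i]=0$ of \cite{V6} therefore holds for the series. It says that the component $L_n$ of degree $n$ of the series $\sum_iX_i\xi_i$ is cyclically invariant. So we can take $U_q=\sum_nL_n/n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:upper}]
Define $u\in(0,1)$ by $u/(1-u)=\gamma+\alpha\bar r^3$, and put
$$a=u^2+(1-u)^2\gamma,\qquad b=(1-u)^2\alpha .$$
Then $a+b\bar r^3=u<\bar r$. We iterate $r\mapsto a+br^3$ starting from $0$, and we apply the inequality of arithmetic and geometric means to $a/2,a/2,b\bar r^3$. This gives
\begin{equation}\label{eq:subcritical}
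\sum_kN_kb^ka^{2k+1}\le\bar r,\qquad\tfrac{27}4a^2b<1 .
\end{equation}

Let $f=P(Y)\Omega$ have norm $1$. We must bound $\tau(X_iP(Y))=(f,x_i)$ uniformly in $P$. Start from the word $x_i$ and call its letter \emph{active}. Given a tensor $\zeta$ whose leftmost active letter is in position $p$, replace it by
$$\bigl(u+(1-u)K_p\bigr)\zeta+(1-u)c\,B_p\zeta+(1-u)\sum_\delta E_{p,\delta}\zeta .$$
By \eqref{eq:rule}, this does not change the pairing with $f$. In the first term the letter becomes inactive. In the second, the letter and its two new neighbours are active. In a defect term, the letter and all new letters are inactive.

Each step either lengthens the word or lowers the number of active letters, and words longer than the degree of $P$ pair to zero with $f$. Therefore $(f,x_i)=\sum_\omega(f,\zeta_\omega)$, where $\omega$ runs through the completed histories of this procedure. Such a history is a ternary tree in which each leaf is either ordinary or labelled by a defect.

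Let the tree be $F\in\cT_k$, with $l$ ordinary leaves and with defects of total order $m$. Then $\zeta_\omega$ has length $n=2k+1+2m$, and
$$\|\zeta_\omega\|_0\le\bigl((1-u)|c|\bigr)^ka^{l/2}\prod_{\text{defects}}\ee(\delta).$$
Write each letter as an index tensored with a colour. Then $\zeta_\omega$ is the tensor product of $t_Fe_i$, placed in the indices of the $2k+1$ positions not created by defects, with a vector in all the other factors.

Fix $k$, the sequence of labels of the leaves, and the set of the $2m$ positions created by defects. Each tree occurs at most once with these data. By Lemma \ref{lem:trees}, the corresponding sum of the $\zeta_\omega$ has norm at most $(N_k\lambda_d^{k+1})^{1/2}$ times the bound above.

By Lemma \ref{lem:norms}, the component $f_n$ of degree $n$ satisfies $\|f_n\|_0\le(1+2|q|)^n\|f_n\|$. So the square of the contribution of the histories without defects is at most
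$$\sum_k(1+2|q|)^{4k+2}N_k\lambda_d^{k+1}\bigl((1-u)c\bigr)^{2k}a^{2k+1}.$$
By \eqref{eq:subcritical} and dominated convergence, the upper limit of this is at most $\bar r$.

For the other histories fix $\eta>0$, and assume $2|q|\le\eta$. The number of sets of positions is $\binom n{2m}\le(1+\eta)^n\eta^{-2m}$. Summing over the labels, we bound their contribution by
$$\sum_k(N_k\lambda_d^{k+1})^{1/2}\bigl((1-u)|c|\bigr)^k(1+\eta)^{4k+2}\Bigl[(\sqrt a+\ee)^{2k+1}-\sqrt a^{\,2k+1}\Bigr],$$
where $\ee=\sum_\delta\ee(\delta)\bigl((1+\eta)^2/\eta\bigr)^{2k(\delta)}$. By \eqref{eq:defects} we have $\ee\to0$. If $\eta$ is small, the series is eventually dominated by a fixed geometric series, by \eqref{eq:subcritical}. So it tends to $0$. None of these bounds depends on $P$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lower}]
Starting from $\rho=0$, iterate the map $\rho\mapsto\rho'$ given by $\rho'_\pm/(1-\rho'_\pm)=\gamma_\pm+\alpha\rho_\pm Q$. The iterates increase to the smallest solution of \eqref{eq:fixed}. Write $\rho_i$ for $\rho_\pm$ according to the half containing $i$. In parallel, starting from $m_i=0$, define tensors by
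\begin{equation}\label{eq:amp}
m_i'=\rho_i'x_i+(1-\rho_i')\Bigl(\sqrt{\gamma_i}s_i+\frac c{\sqrt d}\sum_jm_j\otimes m_i\otimes m_j\Bigr).
\end{equation}
We keep the number of iterations fixed while $d\to\infty$.

Each $m_i$ is a finite sum over trees $F$. The entries of the term of $F$ are bounded by a constant times those of $t_Fe_i$. So the terms of different trees have inner product $O(1/d)$. Tensors belonging to different $i$ are orthogonal, since $i$ is the only index which occurs an odd number of times. By induction we get $(m_i,x_i)=\rho_i$ and $\|m_i\|_0^2\to\rho_i$, because
$$\rho_i'^2+(1-\rho_i')^2(\gamma_i+\alpha\rho_iQ)=\rho_i'.$$

We claim that $f=m_i$ satisfies \eqref{eq:rule} up to $o(1)\|\zeta\|_0$. The defect terms are negligible by \eqref{eq:defects}. Apply the transpose of $1-K_p-cB_p$ to the triple product in \eqref{eq:amp}. The terms in which all letters involved lie in one of the three factors add up to $o(1)$. This follows from the induction hypothesis and from orthogonality in $j$.

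In the remaining terms, two letters from different factors are contracted. Such a term is $O(1/d)$ unless these letters form a block of $\pi_F$. In that case the block is the one created at the root, and since it encloses a single letter, $F$ has only one internal node. This term combines with the linear part of \eqref{eq:amp} to give $x_i$ times
$$\rho_i'-(1-\rho_i')\gamma_i-(1-\rho_i')c^2\rho_i\frac1d\sum_j\rho_j^2=o(1).$$
This proves the claim.

The part of $Y_{i_1}\cdots Y_{i_n}\Omega$ which has only the colour $s$ is $s_{i_1}\cdots s_{i_n}$ plus shorter words. So there is a polynomial $P$, of degree at most that of $m_i$, such that $P(Y)\Omega-m_i$ has no such part. This difference satisfies \eqref{eq:rule} up to $o(1)$. The right side of \eqref{eq:rule} involves only longer words or words with fewer letters of colour $x$. By downward induction on the length and upward induction on the number of such letters, $\|P(Y)\Omega-m_i\|_0\to0$. Hence
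$$r_i(\gamma)\ge\frac{|\tau(X_iP(Y))|^2}{\|P(Y)\|_2^2}\longrightarrow\rho_i .$$
Finally we let the number of iterations tend to infinity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:compare}]
Put $R=R_0+1$. Let $\phi\in C_c^\infty(\mathbb R)$ be real and equal to the identity on $[-R,R]$. Let $\psi\ge0$ be smooth, zero on $[-R,R]$, and equal to $x^2$ for large $|x|$. Define
$$\mathcal V(M)=N^2\Bigl(\tr U_q\bigl(\phi(M_1),\dots,\phi(M_d)\bigr)+\sum_i\tr\psi(M_i)\Big).$$
The second derivative of $\tr\prod_ke^{it_kM_{i_k}}$ in a direction $M'$ has modulus at most $(\sum_k|t_k|)^2\|M'\|_2^2$. By Fourier inversion, and since $U_q$ is entire, the Hessian of $\mathcal V$ is bounded uniformly in $N$.

Let $M_t$ solve $dM_t=dZ_t-\frac12\nabla\mathcal V(M_t)\,dt$ with $M_0=M^N$, where $Z_t$ is a standard Brownian motion. The law of $M_t$ follows the Wasserstein gradient flow of the entropy relative to $e^{-\mathcal V}$. By the regularizing estimate for semiconvex gradient flows \cite[Chapter 11]{AGS}, its relative entropy at time $t$ exceeds that of any measure $\nu$ by at most $C\,W_2(\nu,\mathrm{law}(M_0))^2$. Here $C$ depends only on $t$ and on the lower bound for the Hessian. Thus
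\begin{equation}\label{eq:evi}
h(M_t)-N^{-2}\E\mathcal V(M_t)\ge h(\tilde M^N)-\E\tr U_q(\tilde M^N)-C\,\E\|M^N-\tilde M^N\|_2^2 .
\end{equation}

It remains to identify the moments of $M_t$ for a small $t>0$. While the operator norms are at most $R$, the drift is $-\frac12DU_q(M_t)$, which is bounded in operator norm. So with probability tending to one, the norms stay below $R$ on a fixed time interval. By It\^o's formula, the martingale part of $\tr w(M_t)$ has quadratic variation $O(N^{-2})$ up to the exit time. The moment processes are therefore tight. Every limit $\omega_t$ satisfies $|\omega_t(w)|\le R^{|w|}$, $\omega_0=\tau_q$ and
$$2\dot\omega_t(w)=\sum_i\bigl(\omega_t\otimes\omega_t(\partial_iD_iw)-\omega_t(D_iU_q\,D_iw)\bigr).$$

The constant $\tau_q$ is a solution. Let $\mu_t=\omega_t-\tau_q$ and $\|\mu\|_\rho=\sup_w|\mu(w)|\rho^{-|w|}$. For $2R\le\rho<\rho'\le3R$, subtracting the two equations gives $|\dot\mu_t(w)|\le C|w|\rho^{|w|}\|\mu_t\|_\rho$. Hence $\|\dot\mu_t\|_{\rho'}\le C\|\mu_t\|_\rho/(\rho'-\rho)$. Iterating this with $k$ equal steps yields $\|\mu_t\|_{3R}\le2(Ckt)^k/k!$. For small $t$ this tends to $0$ as $k\to\infty$.

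For such a $t$, the tuple $M_t$ lies in any given set of microstates with probability tending to one. Since $\E\|M_t\|_2^2$ is bounded, the complementary event contributes at most $o(1)$ to $h(M_t)$. Hence $\limsup h(M_t)\le\chi(X)$. As $N^{-2}\mathcal V$ is bounded below, we also have $\liminf N^{-2}\E\mathcal V(M_t)\ge\tau_q(U_q)$. Now \eqref{eq:evi} gives the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:field}]
Write the words of $P$ on a circle, and mark one letter by $o$ in all possible ways. We read marked words starting from the mark. Applying $\Phi^+_{\{\emptyset\}}$ gives
$$g=\sum_ie_i\otimes D_iP(X)\Omega .$$
Let $\Lambda$ be the result of applying $\Phi^+$ with all arcs allowed. The weight of a system does not depend on which free letter is marked. So each homogeneous component $\Lambda_n$ is cyclically invariant. Lemma \ref{lem:arcs} gives $g=\Phi^-_{\{\{o\}\}}\Lambda$, that is,
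\begin{equation}\label{eq:cyclic}
\Lambda_n=c\,B_1^*\Lambda_{n+2}+g_n+(E\Lambda)_n,
\end{equation}
where $E$ collects the defects and lowers the degree. Let $\cX_\rho$ be the space of sequences with $\rho^{-n}\|\Lambda_n\|_0\to0$, normed by the supremum of these numbers. For $\rho\le2$, \eqref{eq:defects} shows that $E$ has norm $O(|q|)$ on $\cX_\rho$ and is norm continuous in $q$.

Next we express $\dot\tau_q(P)$ through $\Lambda$. Differentiating $q^{cr(\pi)}$ selects a crossing. Mark its four endpoints by $o_1,\dots,o_4$ in cyclic order, which can be done in four ways. Let $\cB$ consist of the empty set, the single marks, and the pairs of marks not containing $o_1$. Each remaining block of $\pi$ bounds exactly one arc in $\cB$. The number of marks in this arc is the number of selected blocks which the block crosses. Moreover, no two arcs in $\cB$ cover the circle.

Hence $4\dot\tau_q(P)$ is obtained by marking $P$ in all ways, applying $\Phi^+_\cB$, and pairing with $\sum_{i,j}e_ie_je_ie_j$. By Lemma \ref{lem:arcs}, we may instead put three further marks on $\Lambda$ and apply $\Phi^-$ for the complement of $\cB$. Arcs in this complement contain at least two marks, and any two of them share a mark. Therefore
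\begin{equation}\label{eq:derivative}
4\dot\tau_q(P)=\sum_{k\ge0}(\Lambda_{2k+4},u_k),\qquad\|u_k\|_0\le(2k+3)!\,d\,|c|^k|q|^{k(k+1)/2},
\end{equation}
where $u_0=\sum_{i,j}e_ie_je_ie_j$ and each $u_k$ is polynomial in $q$.

i) By cyclic invariance, \eqref{eq:cyclic} holds with any $B_p$ in place of $B_1$, if the last two terms are rotated. For $F\in\cT_k$ we apply this once for each internal node, and then we average over $F$. With $\bar t=N_k^{-1}\sum_Ft_F$ we obtain
$$\Lambda_n=c^k(\bar t^{\,*}\otimes1)\Lambda_{n+2k}+\bigl(T'(g+E\Lambda)\bigr)_n .$$
The norm of $T'$ on $\cX_\rho$ is bounded in terms of $k$ alone. By Lemma \ref{lem:trees}, $\|\bar t\|^2\le N_k^{-1}+d^{-1}$.

Since $\alpha_1<27/4$, we can fix $k$ with $\alpha_1^k/N_k\le1/16$. Put $\rho=2^{1/(2k)}$. For large $d$ the last equation then has the form $\Lambda=T\Lambda+T'g$, with $\|T\|\le3/4$ on $\cX_\rho$. We insert $\Lambda=(1-T)^{-1}T'g$ into \eqref{eq:derivative}. This exhibits $\dot\tau_q(P)$ as a bounded functional of $g\in\cX_\rho$, continuous in $q$. Such a functional has the form $\sum_n(g_n,v_n)$ with $\sum_n\rho^n\|v_n\|_0<\infty$.

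We rewrite it in the $q$-inner product to obtain the $V_i$. By Lemma \ref{lem:norms} the exponential decay survives, since $1+2|q|<\sqrt\rho$ for large $d$. Finally, $\dot\tau_q$ and $D_i$ commute with the involution, so we may replace $V_i$ by its self-adjoint part.

ii) On $\cX_{1/4}$ the first term in \eqref{eq:cyclic} has norm at most $|c|/16$. So there we can solve \eqref{eq:cyclic} directly by a Neumann series. By continuity, \eqref{eq:derivative} extends to the entire series $P=U_q$, for which $g=\sum_ie_i\otimes\xi_i$. By Lemma \ref{lem:conj},
$$\|g_4+qu_0\|_0+\sup_{n\ge6}4^n\|g_n\|_0=O(|q|\sqrt d).$$
As the Neumann series lowers degrees, the same bound holds with $\Lambda$ in place of $g$. Since $\|u_0\|_0=d$, we get $4\dot\tau_q(U_q)=-qd^2+O(|q|d^{3/2})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flow}]
In this proof constants may depend on $d$. Let $\xi\circ\eta=(W_q\xi)(X)\eta$ be the product of the algebra, written on tensors. We recall the formula for a product of three homogeneous tensors \cite{EP,CIW}:
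\begin{equation}\label{eq:triple}
\xi\circ\eta\circ\zeta=\sum_{j,j',k\ge0}q^{k\ell}\,\tau(\xi_3\circ\eta_1)\,\tau(\eta_3\circ\zeta_1)\,\tau(\xi_2\circ\zeta_2)\;\xi_1\otimes\eta_2\otimes\zeta_3 .
\end{equation}
Each tensor has been split into three parts by the adjoint of concatenation. The three contractions have the degrees $j,j',k$, and $\ell$ is the degree of $\eta_2$.

Replace $\xi\otimes\zeta$ by any $Z\in H^a_q\otimes H^b_q$. The third contraction has norm $d^{k/2}$. By Lemma \ref{lem:norms} and the Cauchy--Schwarz inequality, each term of \eqref{eq:triple} has norm at most
\begin{equation}\label{eq:triple-bound}
C|q|^{k\ell}d^{k/2}\|Z\|\,\|\eta\| .
\end{equation}
The case $\zeta=\Omega$ gives Bo\.zejko's inequality $\|(W_q\xi)(X)\|\le C(n+1)\|\xi\|$ in degree $n$ \cite{Bo99}. Let $\cS_q\subset\cF_q$ consist of the vectors whose components decay faster than any power of the degree. It is thus a dense $*$-subalgebra of $C^*(X)$, and its product is continuous, uniformly in $q$.

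\emph{The generator.} Let $\partial_V$ be the derivation from polynomials to $\cS_q$ which sends the $i$-th variable to $V_i$. Then $\tau(\partial_VP)=\dot\tau_q(P)$ by Lemma \ref{lem:field}. On tensors of finite degree define
$$G\xi=-(\dot W_q\xi)(X)\Omega-\partial_V(W_q\xi).$$
Differentiating $W_q(\xi\circ\eta)=W_q\xi\cdot W_q\eta$ gives
\begin{equation}\label{eq:leibniz}
\tfrac d{dq}(\xi\circ\eta)=G(\xi\circ\eta)-G\xi\circ\eta-\xi\circ G\eta .
\end{equation}
The vacuum component of $G\xi$ is $-\frac d{dq}\tau_q(W_q\xi)=0$, and $G$ commutes with the involution. Hence
\begin{equation}\label{eq:skew}
\tfrac d{dq}\langle\xi,\eta\rangle_q=-\langle G\xi,\eta\rangle_q-\langle\xi,G\eta\rangle_q .
\end{equation}

Let $G_{mn}$ be the block of $G$ from degree $n$ to degree $m$, and assume first that $m\ge n$. Since $\dot W_q$ lowers degrees, only $\partial_V$ contributes. For $\xi\in H^n_q$, formula \eqref{eq:quotient} writes $\partial_iW_q\xi$ as a sum of tensors $Z\in H^a_q\otimes H_q^b$ with $a+b<n$. Their norms add up to at most $Cn\|\xi\|$. Indeed, there are $n$ positions for the mark. Splitting off the letters touched by a system of $k$ arcs and rejoining the rest costs a factor $C^{k+1}$, by Lemma \ref{lem:norms}. So \eqref{eq:defects} applies.

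We insert the component of $V_i$ of degree $l$ between the legs of $Z$ and use \eqref{eq:triple}. A term of degree $m\ge n$ must have $\ell\ge2k+1$ and $l>m-n$. There are at most $(l+1)^3$ such terms, and they satisfy $|q|^{k\ell}d^{k/2}\le(q^2|c|)^k\le1$. By \eqref{eq:triple-bound} and Lemma \ref{lem:field}, there is $\theta_1<1$ with
\begin{equation}\label{eq:blocks}
\|G_{mn}\|\le C\min(m,n)\,\theta_1^{|m-n|}.
\end{equation}
For $m<n$, \eqref{eq:skew} gives $G_{mn}=-G_{nm}^*$. So \eqref{eq:blocks} holds for all $m,n$. All blocks are continuous in $q$.

\emph{The flow.} In each degree solve $\dot O=G_{nn}O$ with $O(0)=1$. By \eqref{eq:skew} this defines a unitary $O:\cF_0\to\cF_q$. The matrix $\tilde G=O^{-1}(G-\bigoplus_nG_{nn})O$ is skew-symmetric on the fixed space $\cF_0$ and satisfies \eqref{eq:blocks}. Let $\mathcal N$ be multiplication by $n+1$ in degree $n$. By Schur's test, $[\mathcal N^k,\tilde G]\mathcal N^{-k}$ and $\mathcal N^k\tilde G\mathcal N^{-k-1}$ are bounded for every $k$.

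Truncate the equation $\dot\xi=\tilde G\xi$ to finitely many degrees. By Gronwall's inequality, all norms $\|\mathcal N^k\xi\|$ and $\|\mathcal N^k\dot\xi\|$ are bounded independently of the truncation. By compactness, the full equation has a solution in $\cS_0$ for every initial time and every initial value in $\cS_0$. Solutions have constant norm, so they are unique. Undoing the conjugation by $O$, we obtain unitaries $\cU_q:\cF_0\to\cF_q$ which solve $\dot\xi=G\xi$, fix $\Omega$, and map $\cS_0$ onto $\cS_q$.

Identity \eqref{eq:leibniz} holds equally for $\tilde G$ and the product $O^{-1}(O\xi\circ O\eta)$. In integrated form it extends to $\cS_0$ by continuity. It says that the product of two solutions is a solution. By uniqueness, $\cU_q$ is multiplicative. Hence conjugation by $\cU_q$ is a trace-preserving isomorphism from $C^*(S)$ onto $C^*(X)$.

Let $X(q)$ be the preimage of $X$. For $\eta\in\cS_0$ we have $\langle\eta,X_i(q)\rangle_0=\langle\cU_q\eta,e_i\rangle_q$. By \eqref{eq:skew}, the derivative of this is $\langle\cU_q\eta,V_i\rangle_q$. Its modulus is at most the $L^1$-norm of $\eta$ times the operator norm of $V_i$. This is the Lipschitz bound.
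\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:calculus}]
For $\gamma>0$ and $Q\ge0$, let $R=R(\gamma,Q)\in(0,1)$ be the unique solution of $\gamma=R/(1-R)-\alpha QR$. With $\beta=(1-R)^{-2}-\alpha Q>0$, its partial derivatives are
$$R_\gamma=1/\beta,\qquad R_Q=\alpha R/\beta,\qquad R_{\gamma\gamma}=-2(1-R)^{-3}\beta^{-3}.$$
The function $F=\gamma R+R+\log(1-R)+\alpha QR^2/2$ satisfies $F_\gamma=R$ and $F_Q=\alpha R^2/2$. Put
$$\Psi(u,v,Q)=\tfrac12\bigl(F(u+v,Q)+F(u-v,Q)\bigr)-\alpha Q^2/4 .$$
The solutions of \eqref{eq:fixed} for $\gamma_\pm=u\pm v$ correspond monotonically to the zeros of $\Psi_Q$. For $v=0$ these zeros are given by $\Theta(\sqrt Q)=u$.

The function $\Theta$ has a non-degenerate local maximum at the point $a<1/2$ with $3\alpha a^2(1-a)^2=1$. It takes the value $\Theta(a)$ once more, at a point $b>a$ with $\Theta'(b)>0$. Follow the smallest zero of $\Psi_Q$ along the ray $v=tu$. For $t=0$ it is simple and smooth, except for a jump from a fold at $a^2$ to a simple zero at $b^2$.

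The same description holds for small $t$. On compact sets of $u>0$ this follows from the implicit function theorem. For very small or very large $u$, the $\rho_\pm$ are close to $0$ or to $1$. Then $(R^2)_Q=2\alpha R^2/\beta<1$, so the zero is simple.

Away from the jump, the derivative of $\Psi$ along the ray is $\frac12\sum_\pm a_\pm\rho_\pm$. The difference between $\Psi$ and $\frac12\sum_\pm F(ua_\pm,0)$ tends to $0$ as $u\to0$, and to $\alpha/4$ as $u\to\infty$. So the left side in the lemma equals $\alpha/4-J$, where $J$ is the jump of $\Psi$. For $t=0$ we know that $J=2\Delta(\alpha)$.

Since $\Psi$ is even in $v$, we parametrize the fold by $y=v^2/2$. It suffices to show that $J'=dJ/dy<0$ at $y=0$. We have
$$\Psi=F(u,Q)+yR_\gamma(u,Q)-\alpha Q^2/4+O(y^2).$$
Let $\beta_a$ and $\beta_b$ be the values of $\beta$ at the two ends of the jump. Then $\beta_a=2\alpha a^2=\frac23(1-a)^{-2}$. At the fold we have $\Psi_Q=\Psi_{QQ}=0$. Differentiating the first equation gives
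$$\frac{du}{dy}=-\frac{(R^2)_{\gamma\gamma}}{(R^2)_\gamma}=\frac{4a-1}{\beta_a\,a(1-a)} .$$
Since $\Psi_Q$ vanishes at both ends, $J'=(b-a)\,du/dy+1/\beta_b-1/\beta_a$.

The equations $\Theta(b)=\Theta(a)$ and $\Theta'(a)=0$ give $(1-b)(b+2a)=3a^2$. Put $s=b/a>1$ and $p=s^2+s+1$. Then
$$a=\frac{s+2}{s^2+2s+3},\qquad\frac{1-a}{1-b}=\frac p3,\qquad\frac{\beta_a}{\beta_b}=\frac6{p^2-3s^2}.$$
Therefore
$$\beta_aJ'=\frac{(s-1)(5+2s-s^2)}p+\frac6{p^2-3s^2}-1=-\frac{s(s-1)^4(s+2)^2}{p\,(p^2-3s^2)},$$
which is negative.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:crude}]
i) Let $f=P(Y)\Omega$ have norm $1$. We claim that $|(f,\zeta)|\le(2\sqrt\gamma)^l\|\zeta\|_0$ if $\zeta$ has a fixed pattern of colours with $l$ letters of colour $x$. This is clear for $l=0$, and for words longer than the degree of $P$.

We use \eqref{eq:rule}, with downward induction on the length and upward induction on $l$. The term $K_p$ contributes half of the claimed bound. By \eqref{eq:order-k}, the other terms contribute at most the claimed bound times
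$$\sum_{k\ge1}(2k)!\,q_0^{k(k-1)/2}\Bigl(\frac{4\gamma|c|}{(1-q_0)^2}\Bigr)^k .$$
This is at most $1/2$ if $\kappa$ is small. The case $\zeta=x_i$ gives $r(\gamma)\le4\gamma$.

ii) Consider the self-adjoint operator $Tz=j^{-1/2}\sum_{l\le j}Y_lzY_l$ on the $L^2$-space of $(X,S)$. It leaves $L^2(W^*(Y))$ invariant. Split the left factor $Y_l$ into creation and annihilation operators, and apply the Cauchy--Schwarz inequality and \eqref{eq:known}. This gives
$$\Bigl\|j^{-1/2}\sum_{l\le j}Y_l\otimes Y_l^{op}\Bigr\|_{\min}\le C,$$
where $C$ depends only on $q_0$.

Since $S_i$ is centred and free from $Y_1,\dots,Y_j$, it generates the coarse bimodule over these variables. So the spectral projection $\Pi=1_{\{|T|>C\}}$ annihilates $S_i$. It follows that $\Pi X_i=\gamma_i^{-1/2}\Pi Y_i$ lies in $L^2(W^*(Y))$, whence $r_i\ge\|\Pi X_i\|_2^2$. On the other hand,
$$TX_i=q\sqrt j\,x_i+j^{-1/2}\sum_{l\le j}(x_l+s_l)\otimes x_i\otimes(x_l+s_l),$$
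and the second term has norm at most $2\sqrt6$. Hence $\|(1-\Pi)X_i\|_2\le2\sqrt6/(|q|\sqrt j-C)$ once $|q|\sqrt j>C$. For large $K_0$ this gives $r_i\ge1/2$.
\end{proof}

\section{On the two thresholds}

For $d$ independent SYK models we have $q^2=e^{-4\lambda}$. So the entropies per Hamiltonian separate when $\lambda$ drops below $\frac14\log(3d/16)+o(1)$. The difference has a concrete meaning. By the proof of Theorem \ref{thm:gap}, it measures how much better a matrix approximation of $X$ can be recovered from a noisy copy by arbitrary functions than by non-commutative polynomials.

Both constants also occur in the spherical $4$-spin glass with covariance $\alpha r^4/4$. There $\alpha<16/3$ is the condition for sampling by stochastic localization, and $27/4$ is the dynamical threshold; see \cite{HMP}. This analogy guided our computations, but no proof above uses it.

Some questions remain open. We do not know whether $\chi(X)=\chi^*(X)$ holds exactly for $q^2d\le16/3-\ee$ and large $d$. For $\alpha\ge27/4$ we have shown that there is a gap, but have not determined its size. We also have no result on the Brown measures which are asked about in \cite{PS}.

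\end{document}
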